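# Graph containers, polynomial approximation, and sublinear estimation of optimal transport

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the estimation of the optimal transport cost between two unknown distributions on $k$ points, for a known but arbitrary cost function with values in $[0,1]$. Support size and total variation are special cases, where order $k/\log k$ samples are necessary and sufficient. Those results rely on the functional being a sum over symbols. For general costs, the best previous bound we know of is the $O(k)$ of the plug-in estimator.

We prove that $o(k)$ samples suffice for every cost function: error $\epsilon$ is attainable with $k/\log^{(J)}k$ samples, where $J=O(1/\epsilon)$ is the number of iterated logarithms. For sparse costs we obtain the optimal order $k/\log k$. The same method tests monotonicity of a distribution over any partial order on $k$ elements with $k/(\log k)^{1/3-o(1)}$ samples, against a known lower bound of $k/\log k$. Our procedures combine polynomial estimators with the container method of extremal combinatorics.

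## 1 Introduction

### 1.1 Model

Two populations are often compared through the cost of transporting one onto the other, with costs given by phylogenetic, semantic or physical distances between types. When the sample is much smaller than the number of types, almost all of the mass to be transported may sit on types that were never observed. We ask whether the cost can be estimated nonetheless.

Let $c:[k]\times[k]\to[0,1]$ be known. For distributions $P,Q$ on $[k]$, define
$$
W_c(P,Q)\triangleq\min_\pi\sum_{i,j}c_{ij}\pi_{ij},
$$
where $\pi$ ranges over the couplings of $P$ and $Q$. We observe $n$ independent samples from each distribution. The *sample complexity* is
$$
n^*(c,\epsilon)\triangleq\min\Big\{n:\ \exists\,\hat W\text{ such that }\mathbb P\big[|\hat W-W_c(P,Q)|>\epsilon\big]\le0.1\text{ for all }P,Q\Big\}.
$$
Since $W_c$ is 1-Lipschitz in total variation in each argument, plugging in the empirical distributions gives $n^*(c,\epsilon)\lesssim k/\epsilon^2$.

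This model contains the support size problem of Wu and Yang [WY19]. Take $c_{ij}=\mathbf 1\{i\ne j\}$, let $Q$ be uniform, and suppose every non-zero mass of $P$ is at least $1/k$. If $S(P)$ is the support size of $P$, then
$$
W_c(P,Q)=\sum_i\Big(\frac1k-p_i\Big)_+=1-\frac{S(P)}k. \tag{1}
$$
Their sublinear estimator approximates each summand by a polynomial. A general transport cost has no such decomposition and no symmetry. It is the value of a linear program in which the unseen masses interact.

### 1.2 Main results

Our first result shows that the unseen part can be accounted for whatever the cost.

**Theorem 1.** *There is an absolute constant $C$ such that, for every $\epsilon\in(0,\frac12)$ and all sufficiently large $k$,*
$$
\frac{k}{\log k}\ \lesssim_\epsilon\ \sup_c\,n^*(c,\epsilon)\ \le\ \frac{k}{\log^{(J)}k},\qquad J=\lceil C/\epsilon\rceil .
$$

In particular, each of the following can be estimated to any fixed accuracy from $o(k)$ samples.

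- **Earth mover's distance** in any $k$-point metric space of diameter one.
- **Failure of stochastic dominance** in any partial order, $\max_U(P(U)-Q(U))$ over up-sets $U$. Here $c_{ij}=\mathbf 1\{i\not\preceq j\}$.
- **Optimal adversarial classification error** between $P$ and $Q$ under any known set of allowed perturbations. This is $(1-W_c)/2$ for a zero-one cost [BCM19].

Convexity and the Lipschitz property do not explain Theorem 1. Some functionals with both properties require $\Omega(k)$ samples (Proposition 2).

Call $c$ *$\Delta$-sparse* if each row and each column has at most $\Delta$ entries below 1. For such costs we determine the order in $k$.

**Theorem 2.** *Fix $\epsilon\in(0,\frac12)$ and $\Delta\ge1$. Then*
$$
\sup_{c\ \Delta\text{-sparse}}n^*(c,\epsilon)\asymp_{\epsilon,\Delta}\frac k{\log k}.
$$

Next let $\preceq$ be a known partial order on $[k]$. A distribution is *monotone* if $p_u\le p_v$ whenever $u\preceq v$. A tester must accept monotone distributions and reject those at total variation distance at least $\epsilon$ from every monotone distribution, each with probability at least 0.9.

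**Theorem 3.** *Fix $\epsilon\in(0,1)$ and $a\in(0,\frac13)$. Over every partial order on $[k]$, monotonicity can be tested with $O_{\epsilon,a}(k/\log^ak)$ samples.*

For small constant $\epsilon$, a directed matching already requires $\Omega(k/\log k)$ samples [AGPRY19]. The worst case over partial orders is therefore $k/(\log k)^{\Theta(1)}$.

The bounds in Theorem 1 do not match, and we do not know whether $O_\epsilon(k/\log k)$ samples suffice for all costs. The procedures of Theorems 1 and 3 take exponential time.

### 1.3 Previous work

Valiant and Valiant [VV11a, VV11b] showed that order $k/\log k$ samples are necessary and sufficient for support size, entropy and total variation. Polynomial approximation and moment matching later gave the optimal dependence on the accuracy [WY19, WY16, JVHW15, JHW18]. See [FH26, Wan26] for the testing version of the support size problem. General theories exist for symmetric functionals [ADOS17, HJW18] and for additive ones [HO19]. Transport costs belong to neither class.

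Do Ba et al. [DNNR11] estimate the earth mover's distance on cubes and trees. Niles-Weed and Rigollet [NR22] used moment matching to prove the lower bound $(n\log n)^{-1/d}$ for estimating Wasserstein distances on $[0,1]^d$, where the plug-in rate is $n^{-1/d}$. That gap concerns vanishing accuracy, and our results do not close it. Identity testing with respect to general classes of test functions is studied in [BDF26].

Testing monotonicity of distributions goes back to [BKR04]. Bhattacharyya et al. [BFRV11] considered general partial orders, and gave a nearly linear lower bound together with sublinear testers for special orders. Aliakbarpour et al. [AGPRY19] raised the lower bound to $k/\log k$ and matched it for bipartite orders of bounded degree. To our knowledge, no $o(k)$ bound was known for all partial orders.

We use several ideas from elsewhere.

- Lemma 1 combines Jackson's approximation operator with the sample splitting and unbiased polynomial estimates of [WY16, JVHW15]. Compare [HJW18].
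- Local approximation of covering programs, and its use in sublinear algorithms, goes back to [KMW06, PR07].
- Lemma 3 is a weighted form of the Kleitman–Winston algorithm [KW82]. Containers have been applied to graph property testing in [BS23].
- Choosing among rapidly growing scales by pigeonhole follows the strong regularity lemma [AFKS00].

The new step is to combine them so that a union bound survives the very large variance of polynomial estimators.

### 1.4 Organization

Section 2 states the lower bounds. Section 3 constructs the estimator and Section 4 the monotonicity tester. The lower and upper bounds are proved in Sections 5 and 6.

### 1.5 Notations

Logarithms are natural, and $\log^{(j)}$ and $\exp^{(j)}$ denote $j$-fold iterates. Inequalities between vectors and the operations $\wedge$, $\vee$, $(\cdot)_+$ are entrywise. For a signed measure $\mu$, $\|\mu\|$ is the total mass of $|\mu|$. The letter $C$ denotes an absolute constant that may change from line to line. Subscripts on $O$, $\lesssim$ and $\asymp$ list the parameters on which implied constants may depend.

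## 2 Minimax lower bounds

Identity (1) transfers the support size lower bound to a 1-sparse cost.

**Proposition 1.** *For $c_{ij}=\mathbf 1\{i\ne j\}$ and fixed $\epsilon\in(0,\frac12)$, we have $n^*(c,\epsilon)\gtrsim_\epsilon k/\log k$.*

By duality, $W_c$ is a maximum of bounded linear functionals. A standard random coding argument shows that this alone gives no saving.

**Proposition 2.** *For all large even $k$ there is a family $\mathcal F$ of subsets of $[k]$ such that estimating $\max_{A\in\mathcal F}P(A)$ within $0.1$, with probability $0.9$, requires more than $k/32$ samples.*

What distinguishes optimal transport is that its dual constraints are convex and involve only two coordinates each.

## 3 Estimator via containers and polynomial approximation

We work with a covering program. Let $V$ be a finite set with symmetric weights $w_{uv}\in[0,1]$. A *cover* is a vector $y\in[0,1]^V$ with $y_u+y_v\ge w_{uv}$ for all $u\neq v$. For $x\in\mathbb R_+^V$ and $\ell\in[0,1]^V$, define
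$$
\tau_\ell(x)\triangleq\min\{\langle x,y\rangle:\ y\text{ a cover},\ y\ge\ell\},\qquad\tau\triangleq\tau_0 .
$$
Then $\tau_\ell\ge\tau$, and $\tau_\ell$ is 1-Lipschitz in $\|\cdot\|_1$. The constraints not implied by $y\ge\ell$ form the graph
$$
H_\ell\triangleq\{uv:\ \ell_u+\ell_v<w_{uv}\}.
$$

For transport, let $V$ be two copies of $[k]$. Put $w_{ij}=1-c_{ij}$ between the copies and $w=0$ inside them, and let $\lambda=(\frac n2P,\frac n2Q)$. Any nonnegative matrix with marginals at most $P$ and $Q$ can be enlarged to a coupling. Hence $1-W_c$ is the maximum of $\sum w_{ij}\pi_{ij}$ over such matrices, and linear programming duality gives
$$
W_c(P,Q)=1-\frac2n\,\tau(\lambda). \tag{2}
$$

In the rest of this section, and in the proofs of its statements, $k$ denotes $|V|$. We assume $\|\lambda\|_1=n$, write $t\triangleq k/n\ge1$, and fix $\epsilon\in(0,1)$. We observe independent vectors $N,N',N''$, each with independent entries distributed as $\mathrm{Poi}(\lambda_v)$. The goal is to estimate $\tau(\lambda)$ within $C\epsilon n$.

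### 3.1 Graphs of bounded degree

The first lemma imitates, in expectation, an oracle that reports $\lambda_v$ accurately even when $\lambda_v\ll1$. The price is a signed measure of large norm.

**Lemma 1.** *For each integer $L\ge1$ there are probability measures $\mathsf K_\lambda$ ($\lambda\ge0$) and signed measures $\hat{\mathsf K}(j,j')$ ($j,j'\in\mathbb Z_+$) on $\mathbb R_+$ with the following properties. For independent $N,N'\sim\mathrm{Poi}(\lambda)$,*
$$
\|\hat{\mathsf K}(N,N')\|\le e^{4L},\qquad\|\mathbb E\hat{\mathsf K}(N,N')-\mathsf K_\lambda\|\le e^{-L}, \tag{3}
$$
$$
\int|\xi-\lambda|\,\mathsf K_\lambda(d\xi)\le C\Big(\sqrt{\lambda/L}+1/L+\lambda/\sqrt L\Big). \tag{4}
$$

The second lemma shows that, on a graph of bounded degree, $\tau_\ell$ is close to a sum of terms that each need few oracle calls. Set
$$
T\triangleq\lceil\Delta^2/\epsilon^2\rceil,\qquad m\triangleq(\Delta+1)^{2T}.
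$$
In a graph of maximum degree $\Delta$, a ball of radius $2T$ has at most $m$ vertices.

**Lemma 2.** *Suppose $H_\ell$ has maximum degree at most $\Delta$, where $\Delta\geq1$. Let $B_v$ be the ball of radius $T$ around $v$ in $H_\ell$. There are Borel functions $\Phi_v$, depending only on $(x_u)_{u\in B_v}$, such that $0\le\Phi_v(x)\le2\Delta x_v$ and $\Phi\triangleq\sum_v\Phi_v$ satisfies*
$$
0\le\Phi(x)-\tau_\ell(x)\le\epsilon\|x\|_1\qquad\text{for all }x\in\mathbb R_+^V .
$$

Let $M\triangleq m/\epsilon^2$ and $L\triangleq\lceil3mt/\epsilon^2\rceil$. We define
$$
\hat\tau_{\ell,\Delta}\triangleq\sum_v\int\Phi_v(\xi\wedge M)\prod_{u\in B_v}\hat{\mathsf K}(N_u,N'_u)(d\xi_u)\ +\ \tau_\ell(N)-\tau_\ell(N\wedge M). \tag{5}
$$
The sum estimates $\tau_\ell(\lambda\wedge M)$. The last two terms are a plug-in correction for large intensities.

**Proposition 3.** *Let $\Gamma(\Delta)\triangleq\exp(40m^2t/\epsilon^2)$. There is an event $E$, determined by $N$ and not depending on $\ell$ or $\Delta$, with $\mathbb P[E^c]\le0.01+1/n$ and the following property. Whenever $H_\ell$ has maximum degree at most $\Delta$,*
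$$
\mathbb P\big[E\cap\{|\hat\tau_{\ell,\Delta}-\tau_\ell(\lambda)|>C\epsilon n\}\big]\le2e^{-2k/\Gamma(\Delta)} .
$$

### 3.2 Arbitrary graphs

Every cover lies above one of a small number of vectors $\ell$ for which $H_\ell$ has bounded degree. We call these vectors *containers*.

**Lemma 3.** *Let $q\ge1$ be an integer. To every cover $y\in\{0,\frac1q,\dots,1\}^V$ and every integer $\Delta\ge1$ one can assign a vector $\ell^\Delta(y)\in\{0,\frac1q,\dots,1\}^V$ so that:*

1. *$\ell^{\Delta'}(y)\le\ell^\Delta(y)\le y$ whenever $\Delta'\ge\Delta$;*
2. *$H_{\ell^\Delta(y)}$ has maximum degree at most $\Delta$;*
3. *the set $\mathcal L_\Delta$ of all vectors $\ell^\Delta(y)$ satisfies $\log|\mathcal L_\Delta|\le2qk/\sqrt\Delta$.*

It is natural to try minimizing $\hat\tau_{\ell,\Delta}$ over $\ell\in\mathcal L_\Delta$. This fails because the union bound needs $\sqrt\Delta\gtrsim\Gamma(\Delta)$, which never holds.

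We use two scales instead. The union bound runs over coarse containers, whose degree is huge and whose number is small. Each coarse container is then replaced by a single fine container above it, the one that is cheapest according to the empirical counts. A pigeonhole argument shows that this replacement loses little for some pair of consecutive scales.

Let $q\triangleq\lceil1/\epsilon\rceil$ and
$$
\Delta_1\triangleq\big\lceil(12qt/\epsilon^2)^2\big\rceil,\qquad\Delta_{j+1}\triangleq\big\lceil(2q\,\Gamma(\Delta_j))^2\big\rceil\quad(1\le j\le q). \tag{6}
$$
Write $\mathcal L_j$ for $\mathcal L_{\Delta_j}$. For $\ell\in\mathcal L_{j+1}$, let $\sigma_j(\ell)$ minimize $\langle N'',\ell'\rangle$ over $\{\ell'\in\mathcal L_j:\ell'\ge\ell\}$. This set is nonempty by Lemma 3. Our estimator is
$$
\hat\tau\triangleq\min_{1\le j\le q}\ \min_{\ell\in\mathcal L_{j+1}}\hat\tau_{\sigma_j(\ell),\,\Delta_j}. \tag{7}
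$$

**Proposition 4.** *If $\Delta_{q+1}\le k$, then $|\hat\tau-\tau(\lambda)|\le C\epsilon n$ with probability at least $0.99-o(1)$. Here $o(1)\to0$ as $k\to\infty$ for fixed $\epsilon$, uniformly in $w$ and $\lambda$.*

## 4 Testing monotonicity

A tester may reject as soon as it finds violations, so one scale of containers is enough. This is why the saving improves to a power of $\log k$.

Let $t=\log^ak$, $n=k/t$ and $\lambda=nP$. Let $d(x)$ be the $\ell_1$ distance from $x$ to the cone of nonnegative monotone vectors. In this section and the corresponding proofs, set
$$
M=(800/\epsilon)^2,\qquad\gamma=\epsilon/40,\qquad\theta_i=(1+\gamma)^i\gamma/t,\qquad\delta=\frac{\gamma}{IMt},
$$
where $I=O_\epsilon(\log t)$ is the least integer with $\theta_{I-1}\ge M$.

**Lemma 4.** *If $d(\lambda\wedge M)\ge\epsilon n/2$, then for some $0\le i<I$ there are at least $\delta k$ disjoint pairs $u\prec v$ with $\lambda_u\ge\theta_{i+2}$ and $\lambda_v\le\theta_i$.*

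**Lemma 5.** *Let $\theta\ge\gamma/t$ and let $s\geq1$ be an integer. There is a randomized function $\hat\phi_{\theta,s}$ of a $\mathrm{Poi}(2\lambda_v)$ count, bounded in absolute value by $\exp(O_\gamma(ts^2))$, whose mean lies in $[-e^{-s},1+e^{-s}]$. The mean is at most $e^{-s}$ if $\lambda_v\le\theta$, and at least $1-e^{-s}$ if $\lambda_v\ge(1+\gamma)\theta$.*

Form the bipartite graph with vertices $v^+,v^-$ ($v\in[k]$) and an edge $u^+v^-$ whenever $u\prec v$. Take $w=1$ on edges and $w=0$ elsewhere. We apply Lemma 3 with $q=1$ and view containers as vertex sets. For a level $i$ and a precision $s$, define
$$
\hat\omega(v^+)=\hat\phi_{\theta_{i+1},s},\qquad\hat\omega(v^-)=1-\hat\phi_{\theta_i,s},
$$
both evaluated on the count of $v$, with independent randomization for different symbols. Let $b(s)=\exp(O_\gamma(ts^2))$ be a bound on these weights, with $b(s)\geq1$. Set
$$
s_1=\lceil\log(100/\delta)\rceil,\qquad\Delta=\big\lceil(10^6\,b(s_1)^2/\delta^2)^2\big\rceil,\qquad s_2=\lceil\log(100\Delta/\delta)\rceil .
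$$
The tester uses three independent Poissonized samples, of mean sizes $n$, $2n$ and $2n$, one for each step below. Steps 2 and 3 are run for every level $0\le i<I$.

1. With counts $N$, reject if $d((N-M)_+)>\epsilon n/4$.
2. With precision $s_1$, let $\hat\ell$ minimize $\sum_{z\in\ell}\hat\omega(z)$ over $\ell\in\mathcal L_\Delta$. Reject if the minimum exceeds $\delta k/10$.
3. With precision $s_2$, reject if $\sum_{u^+v^-\in H_{\hat\ell}}\hat\omega(u^+)\hat\omega(v^-)>\delta k/5$.

The tester accepts if no step rejects.

**Proposition 5.** *For fixed $\epsilon$ and $a<\frac13$, this tester errs with probability at most $0.01+o(1)$, uniformly over partial orders and distributions.*

## 5 Proof of lower bounds

**Proof of Proposition 1.** By [WY19, Theorem 2], for fixed $\epsilon'<\frac12$, estimating $S(P)$ within $\epsilon'k$ with probability 0.9 requires $\Omega_{\epsilon'}(k/\log k)$ samples when all non-zero masses are at least $1/k$. The priors in that proof are supported on $[k]$. By (1), an estimator of $W_c$ with error $\epsilon$ gives an integer estimate of $S(P)$ with error at most $\epsilon k+\frac12$. Take $\epsilon'\in(\epsilon,\frac12)$. ∎

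This proves the lower bounds in Theorems 1 and 2.

**Proof of Proposition 2.** Let $A,A_1,\dots,A_r$ be independent uniformly random subsets of size $k/2$, where $r=\lceil e^{k/32}\rceil$. Put $\mathcal F=\{A_1,\dots,A_r\}$ and $F(P)=\max_jP(A_j)$, and let $U_A$ be the uniform distribution on $A$. Then $F(U_{A_j})=1$ for every $j$. Hoeffding's inequality for sampling without replacement gives
$$
\mathbb P[F(U_A)>3/4]\le re^{-k/16}\to0 .
$$
Let $\mu=\mathbb E\,U_A^{\otimes n}$ and $\mu_{\mathcal F}=\frac1r\sum_jU_{A_j}^{\otimes n}$. Since $U_A^{\otimes n}(x)\in\{0,(2/k)^n\}$, for $n\le k/32$ we have
$$
\mathbb E\,\chi^2(\mu_{\mathcal F}\|\mu)\le\frac1r\sum_{x:\,\mu(x)>0}\frac{\mathbb E[U_A^{\otimes n}(x)^2]}{\mu(x)}\le\frac{2^n}r\to0 .
$$
Fix $\mathcal F$ for which both the conditional probability of $F(U_A)>3/4$ and the divergence tend to zero. An estimator with error 0.1 would distinguish $\mu$ from $\mu_{\mathcal F}$ with probability $0.9-o(1)$, which is impossible. ∎

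## 6 Proof of upper bounds

### 6.1 Proof of Propositions 3, 4 and 5

**Proof of Proposition 3.** Write (5) as $A+D(N)$, where $D(x)\triangleq\tau_\ell(x)-\tau_\ell(x\wedge M)$. Since $\Delta\le m$,
$$
4m\Delta Mt/\epsilon\le4m^3t/\epsilon^3\le L^3/6\le e^L. \tag{8}
$$

*Bias of $A$.* Let $\xi_v\sim\mathsf K_{\lambda_v}$ be independent. By independence and (3), the expectation of the product measure in (5) differs from $\prod_{u\in B_v}\mathsf K_{\lambda_u}$ in norm by at most $(1+e^{-L})^m-1\le2me^{-L}$. The integrand is at most $2\Delta M$. Hence (8) gives
$$
|\mathbb EA-\mathbb E\Phi(\xi\wedge M)|\le4km\Delta Me^{-L}\le\epsilon n .
$$
By (4), Cauchy–Schwarz and $L\ge t/\epsilon^2$,
$$
\mathbb E\|\xi-\lambda\|_1\le C\big(\sqrt{nk/L}+k/L+n/\sqrt L\big)\le C\epsilon n .
$$
Lemma 2 and the Lipschitz property of $\tau_\ell$ now give $|\mathbb EA-\tau_\ell(\lambda\wedge M)|\le C\epsilon n$.

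*Concentration of $A$.* Each summand of $A$ is at most $2\Delta Me^{4Lm}$ in absolute value, and each pair $(N_u,N'_u)$ enters at most $m$ summands. By (8), changing one pair changes $A$ by at most
$$
4m\Delta Me^{4Lm}\le(\epsilon/t)\,e^{5Lm}.
$$
McDiarmid's inequality and $L\le4mt/\epsilon^2$ yield
$$
\mathbb P[|A-\mathbb EA|>\epsilon n]\le2\exp(-2ke^{-10Lm})\le2e^{-2k/\Gamma(\Delta)} .
$$

*The correction.* Let $E$ be the event that
$$
\|N\|_1\le2n\qquad\text{and}\qquad\sum_v\frac{(N_v-\lambda_v)^2}{\lambda_v+\epsilon^{-2}}\le100\,\epsilon^2n .
$$
The last sum has mean at most $\epsilon^2n$. Chebyshev's and Markov's inequalities give $\mathbb P[E^c]\le1/n+0.01$. It remains to show that $|D(N)-D(\lambda)|\le C\epsilon n$ on $E$.

Call $v$ *heavy* if $N_v\vee\lambda_v>M$. There are at most $3n/M$ heavy vertices. Let $Z$ be the set of vertices within distance $2T$ of a heavy vertex in $H_\ell$, so that $|Z|\le3mn/M=3\epsilon^2n$. Let $\tilde x$ equal $N$ on $Z$ and $\lambda$ elsewhere. By Cauchy–Schwarz,
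$$
\|\tilde x-\lambda\|_1\le(100\,\epsilon^2n)^{1/2}\,(n+\epsilon^{-2}|Z|)^{1/2}\le20\epsilon n .
$$
Put $\tilde D(x)=\sum_v[\Phi_v(x)-\Phi_v(x\wedge M)]$. Lemma 2 gives $|\tilde D(x)-D(x)|\le\epsilon\|x\|_1$.

We claim that $\tilde D(\tilde x)=\tilde D(N)$. If $B_v$ contains a heavy vertex, then $B_v\subseteq Z$ and the two $v$-th terms coincide. Otherwise both terms vanish.

Since $D$ is 2-Lipschitz, we conclude that
$$
|D(N)-D(\lambda)|\le\epsilon\|N\|_1+\epsilon\|\tilde x\|_1+2\|\tilde x-\lambda\|_1\le45\epsilon n .\qquad∎
$$

**Proof of Proposition 4.** Write $\Gamma_j=\Gamma(\Delta_j)$. The sequence $\Delta_j$ is increasing, so the hypothesis gives $\Gamma_j\le\sqrt k$ for $j\leq q$. It also gives $t\le\sqrt k$, hence $n\ge\sqrt k$. By (6) and Lemma 3,
$$
\log|\mathcal L_j|\le\epsilon^2n/6,\qquad\log|\mathcal L_{j+1}|\le k/\Gamma_j\qquad(1\le j\le q).
$$

For fixed $\ell\in[0,1]^V$, Bernstein's inequality for Poisson variables gives $\mathbb P[|\langle N''-\lambda,\ell\rangle|>\epsilon n]\le2e^{-\epsilon^2n/3}$. So, with probability $1-o(1)$,
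$$
|\langle N''-\lambda,\ell\rangle|\le\epsilon n\qquad\text{for all }\ell\in\mathcal L_1\cup\dots\cup\mathcal L_q . \tag{9}
$$

Now condition on $N''$. The set $\sigma_j(\mathcal L_{j+1})$ is then fixed. It has at most $e^{k/\Gamma_j}$ members, and their graphs have maximum degree at most $\Delta_j$. By Proposition 3 and a union bound, outside an event of probability at most $0.01+1/n+2qe^{-\sqrt k}$, every estimate in (7) is within $C\epsilon n$ of its target $\tau_{\sigma_j(\ell)}(\lambda)$.

All the targets are at least $\tau(\lambda)$. It therefore suffices to show that, under (9), one of them is at most $\tau(\lambda)+4\epsilon n$.

Round an optimal cover up to multiples of $1/q$. This gives a cover $y$ with $\langle\lambda,y\rangle\le\tau(\lambda)+\epsilon n$. Let $\ell^j=\ell^{\Delta_j}(y)$, so that
$$
y\ge\ell^1\ge\dots\ge\ell^{q+1}\ge0 .
$$
The $q$ numbers $\langle\lambda,\ell^j-\ell^{j+1}\rangle$ sum to at most $n$. Fix $j$ for which this number is at most $n/q\le\epsilon n$, and put $\ell'=\sigma_j(\ell^{j+1})$.

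The vector $\ell^j$ is a candidate in the definition of $\ell'$. Hence (9) gives $\langle\lambda,\ell'\rangle\le\langle\lambda,\ell^j\rangle+2\epsilon n$, and so
$$
\langle\lambda,\ell'-\ell^{j+1}\rangle\le3\epsilon n .
$$
The vector $y\vee\ell'$ is a cover lying above $\ell'$. Both $y$ and $\ell'$ lie above $\ell^{j+1}$, so $y\vee\ell'\le y+\ell'-\ell^{j+1}$. Thus $\tau_{\ell'}(\lambda)\le\tau(\lambda)+4\epsilon n$. ∎

**Proof of Proposition 5.** Implied constants here depend on $\epsilon$. We have $s_1=O(\log t)$, so $\log\Delta$ and $s_2$ are $O(t\log^2t)$. Therefore $\log b(s_2)=O(t^3\log^4t)=o(\log k)$. It follows that $1/\delta$, $\Delta$, $b(s_1)$ and $b(s_2)$ are all $k^{o(1)}$.

*Deviations.* For Step 1, we claim that
$$
\mathbb E|(N_v-M)_+-(\lambda_v-M)_+|\le2\lambda_v/\sqrt M .
$$
If $\lambda_v\ge M/2$, the left side is at most $\sqrt{\lambda_v}$. Otherwise it is at most $\mathbb E(N_v-\lambda_v)^2/(M/2)$. Both bounds imply the claim. By Markov's inequality, with probability at least 0.99,
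$$
|d((N-M)_+)-d((\lambda-M)_+)|\le\epsilon n/4. \tag{10}
$$

In Step 2, each statistic is a sum of $k$ independent terms bounded by $2b(s_1)$. By Hoeffding's inequality, it deviates from its mean by more than $\delta k/100$ with probability at most $2\exp(-\delta^2k/(80000\,b(s_1)^2))$. The graph has $2k$ vertices, so
$$
\log|\mathcal L_\Delta|\le4k/\sqrt\Delta\le4\cdot10^{-6}\,\delta^2k/b(s_1)^2 .
$$
With probability $1-o(1)$, no such deviation occurs for any container at any level.

In Step 3, condition on $\hat\ell$. Each symbol enters at most $2\Delta$ terms, each bounded by $b(s_2)^2$. By McDiarmid's inequality, with probability $1-o(1)$ the statistic is within $\delta k/10$ of its mean at every level.

Assume all these events. Write $\omega=\mathbb E\hat\omega$. The mean of $\hat\omega(u^+)\hat\omega(v^-)$ is $\omega(u^+)\omega(v^-)$, because $u\ne v$. The graph $H_{\hat\ell}$ has at most $k\Delta$ edges.

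*Monotone $P$.* The vector $(\lambda-M)_+$ is monotone, so Step 1 does not reject. At level $i$, the set
$$
Y=\{u^+:\lambda_u\le\theta_{i+1}\}\cup\{v^-:\lambda_v>\theta_{i+1}\}
$$
is a vertex cover by monotonicity. By Lemma 5, $|\omega|\le e^{-s}$ on $Y$ at precision $s$.

Some container is a subset of $Y$. Its statistic in Step 2 is at most $2ke^{-s_1}+\delta k/100<\delta k/10$. In Step 3, every edge has an endpoint in $Y$, so the mean is at most $2k\Delta e^{-s_2}\le\delta k/50$. The tester accepts.

*$P$ far from monotone.* Normalizing a nonnegative vector at most doubles its $\ell_1$ distance to $P$, so $d(\lambda)\ge\epsilon n$. Suppose Step 1 does not reject. Then (10) gives $d((\lambda-M)_+)\le\epsilon n/2$, and subadditivity of $d$ gives $d(\lambda\wedge M)\ge\epsilon n/2$.

Take the level supplied by Lemma 4. It has at least $\delta k$ disjoint edges whose endpoints satisfy $\omega\ge1-e^{-s}$. Suppose Step 2 does not reject at this level, and let $r$ be the number of these edges that meet $\hat\ell$. Then
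$$
r(1-e^{-s_1})-2ke^{-s_1}\le\sum_{z\in\hat\ell}\omega(z)\le0.11\,\delta k,
$$
so $r\le\delta k/2$. At least $\delta k/2$ of the edges therefore remain in $H_{\hat\ell}$. Every other edge contributes at least $-2e^{-s_2}$ to the mean in Step 3. That mean is thus at least
$$
(0.99)^2\,\delta k/2-\delta k/50>0.4\,\delta k,
$$
and Step 3 rejects. ∎

### 6.2 Upper bound parts of Theorems 1, 2 and 3

**Proof of Theorem 1.** First consider the covering program on $k$ vertices. For $\Delta\ge\Delta_1$ we have $\Delta\ge\max\{144,\,q,\,t/\epsilon^2\}$. Hence $T\le2\Delta^3$, $\log m\le4\Delta^4$ and $\log\Gamma(\Delta)\le40\Delta e^{8\Delta^4}$. By (6),
$$
\Delta_{j+1}\le\exp\exp(9\Delta_j^4)\le\exp^{(3)}(\Delta_j).
$$
Take $t=\log^{(3q+1)}k$. For large $k$ we have $\Delta_1\le e^t$, so $\Delta_{q+1}\le\exp^{(3q+1)}(t)=k$ and Proposition 4 applies.

Now apply this to the $2k$ vertices in (2), with $\epsilon$ divided by a suitable absolute constant. The vectors $N,N',N''$ require $\mathrm{Poi}(3n/2)$ samples from each of $P$ and $Q$, and $\lceil2n\rceil$ samples suffice with probability $1-o(1)$. For large $k$,
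$$
\lceil2n\rceil=\Big\lceil\frac{4k}{\log^{(3q+1)}(2k)}\Big\rceil\le\frac k{\log^{(3q+2)}k},
$$
and $3q+2\le C/\epsilon$. ∎

**Proof of Theorem 2.** For a $\Delta$-sparse cost, $H_0$ has maximum degree at most $\Delta$. Apply Proposition 3 with $\ell=0$ and $t=\epsilon^2\log|V|/(80m^2)$, so that $\Gamma(\Delta)=\sqrt{|V|}$. The number $m$ depends only on $\epsilon$ and $\Delta$, so $n=O_{\epsilon,\Delta}(k/\log k)$. Rescale $\epsilon$ and pass to a fixed sample size as above. ∎

**Proof of Theorem 3.** The tester of Proposition 5 uses $\mathrm{Poi}(5n)$ samples, which is at most $6k/\log^ak$ with probability $1-o(1)$. Bounded values of $k$ are handled by learning $P$. ∎

### 6.3 Proof of lemmas

**Proof of Lemma 1.** Let $R=48L$. We use two classical facts [DL93].

- There is an even probability density on $[-\pi,\pi]$, the Jackson kernel, which is a trigonometric polynomial of degree at most $L$ and has second moment at most $C/L^2$. Let $U$ have this density.
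- A polynomial of degree at most $L$ that is bounded by 1 on $[0,1]$ is bounded by $(3+\sqrt8)^L\le6^L$ on the unit disc, by Bernstein's inequality. By Cauchy's estimate, its coefficients are at most $6^L$ in absolute value.

For $\lambda=R\sin^2(\theta/2)\in[0,R]$, let $\mathsf J_\lambda$ be the law of $\zeta=R\sin^2((\theta+U)/2)$. For bounded Borel $g$, the integral $\int g\,d\mathsf J_\lambda$ is an even trigonometric polynomial in $\theta$ of degree at most $L$. It is therefore a polynomial of degree at most $L$ in $\lambda$, bounded by $\|g\|_\infty$ on $[0,R]$. Consequently
$$
\mathsf J_\lambda=\sum_{i=0}^L(\lambda/R)^i\,\alpha_i
$$
for signed measures $\alpha_i$ with $\|\alpha_i\|\le6^L$. Put
$$
\hat{\mathsf J}_j=\sum_{i=0}^L\frac{j(j-1)\cdots(j-i+1)}{R^i}\,\alpha_i ,
$$
so that $\mathbb E\hat{\mathsf J}_N=\mathsf J_\lambda$ for $\lambda\le R$. Define
$$
\hat{\mathsf K}(j,j')=\begin{cases}\text{the point mass at }j',&j'>R/2,\\ \hat{\mathsf J}_j\,\mathbf 1\{j\le3R\},&j'\le R/2.\end{cases}
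$$
Let $\mathsf K_\lambda$ be the law of $\xi$, where $\xi=N'$ if $N'>R/2$ or $\lambda>R$, and otherwise $\xi$ is an independent draw from $\mathsf J_\lambda$.

The first bound in (3) holds because $6^L\sum_{i\le L}3^i\le e^{4L}$. For the second, if $\lambda>R$, the Chernoff bound shows that the error is at most
$$
\mathbb P[N'\le R/2]\,(1+e^{4L})\le2e^{-R/8+4L}\le e^{-L}.
$$
If $\lambda\le R$, we use $(N/R)^L\le e^{N/48}$ and $\mathbf 1\{N>3R\}\le e^{(N-3R)/2}$. The error is at most
$$
\mathbb E\big[\|\hat{\mathsf J}_N\|;\,N>3R\big]\le(L+1)6^L\,e^{-3R/2}\,\mathbb Ee^{25N/48}\le(L+1)6^Le^{-0.8R}\le e^{-L}.
$$

For (4), note that $|\sqrt\zeta-\sqrt\lambda|\le\sqrt R\,|U|/2$. Hence $\mathbb E|\zeta-\lambda|\le C(\sqrt{\lambda/L}+1/L)$. It remains to bound the contribution of the case $\xi=N'$. If $\lambda\ge R/4$, it is at most $\sqrt\lambda\le2\lambda/\sqrt R$. If $\lambda<R/4$, this case forces $|N'-\lambda|\ge R/4$, so the contribution is at most $\mathbb E(N'-\lambda)^2/(R/4)=4\lambda/R$. ∎

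**Proof of Lemma 2.** On the box $\ell\le y\le1$, consider the convex function
$$
G(y)=\sum_vx_vy_v+\sum_{uv\in H_\ell}(x_u\wedge x_v)(w_{uv}-y_u-y_v)_+ .
$$
Its minimum is $\tau_\ell(x)$. Indeed, $G(y)=\langle x,y\rangle$ for covers. Any other $y$ becomes a cover of cost at most $G(y)$ if, for each violated edge, we raise the cheaper endpoint by the deficit and then truncate at 1.

Let $\eta=1/(\Delta\sqrt T)$ and $y^0=\ell$. Let $y^{s+1}_v$ be the projection of $y^s_v-\eta g^s_v$ onto $[\ell_v,1]$, where
$$
g_v^s=1-\sum_{u:\,uv\in H_\ell}\frac{x_u\wedge x_v}{x_v}\,\mathbf 1\{y_u^s+y_v^s<w_{uv}\},\qquad\frac00\triangleq0 .
$$
Then $|g_v^s|\le\Delta$, and $(x_vg_v^s)_v$ is a subgradient of $G$ at $y^s$. For a minimizer $y^*$,
$$
\sum_vx_v(y_v^{s+1}-y_v^*)^2\le\sum_vx_v(y_v^s-y_v^*)^2-2\eta\big(G(y^s)-G(y^*)\big)+\eta^2\Delta^2\|x\|_1 .
$$
Summing over $0\le s<T$ gives
$$
0\le\frac1T\sum_{s<T}G(y^s)-\tau_\ell(x)\le\frac{\Delta\|x\|_1}{\sqrt T}\le\epsilon\|x\|_1 .
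$$
Let $\Phi_v$ be the average over $s<T$ of
$$
x_vy_v^s+\frac12\sum_{u:\,uv\in H_\ell}(x_u\wedge x_v)(w_{uv}-y_u^s-y_v^s)_+ .
$$
Then $\Phi=\frac1T\sum_{s<T}G(y^s)$ and $0\le\Phi_v\le2\Delta x_v$. By induction, $y^s_v$ depends only on the entries of $x$ within distance $s$ of $v$. Hence $\Phi_v$ depends only on the entries in $B_v$. ∎

**Proof of Lemma 3.** Fix an ordering of $V$ and start from $\ell=0$. While $H_\ell$ has an edge, let $u$ be its first vertex of maximum degree, and ask whether $y_u=\ell_u$.

- If no, increase $\ell_u$ by $1/q$.
- If yes, increase $\ell_v$ by $1/q$ for every neighbor $v$ of $u$ in $H_\ell$.

The inequality $\ell\le y$ is preserved. In the second case, this is because $y_v\ge w_{uv}-\ell_u>\ell_v$ and both $y_v$ and $\ell_v$ are multiples of $1/q$. Every step increases $q\|\ell\|_1\le qk$ by at least one, so there are at most $qk$ steps.

Let $\ell^\Delta(y)$ be the vector at the first time that $H_\ell$ has maximum degree at most $\Delta$. Claims 1 and 2 follow.

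Before that time, each answer "yes" increases $q\|\ell\|_1$ by more than $\Delta$, so there are at most $qk/\Delta$ such answers. Their positions determine the run up to that time. Therefore
$$
|\mathcal L_\Delta|\le\sum_{i\le qk/\Delta}\binom{qk}i\le(e\Delta)^{qk/\Delta},
$$
and $\log(e\Delta)\le2\sqrt\Delta$ gives claim 3. ∎

**Proof of Lemma 4.** Suppose the conclusion fails. For each level choose a maximal family of disjoint pairs of the stated kind, and let $Z$ be the set of all their endpoints. Then $|Z|\le2I\delta k=2\gamma n/M$. Define
$$
g_v=\max\{\lambda_u\wedge M:\ u\preceq v,\ u\notin Z\},
$$
with $g_v=0$ if this set is empty. The vector $g$ is monotone and takes values in $[0,M]$.

Let $v\notin Z$. Then $g_v\ge\lambda_v\wedge M$, with equality if $\lambda_v\ge M$. If $\lambda_v<M$, take the least $i\geq0$ with $\lambda_v\le\theta_i$. By maximality, every $u\preceq v$ outside $Z$ satisfies
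$$
\lambda_u<\theta_{i+2}\le(1+7\gamma)\lambda_v+4\theta_0 .
$$
Hence
$$
\|g-\lambda\wedge M\|_1\le M|Z|+7\gamma n+4\theta_0k\le13\gamma n<\epsilon n/2,
$$
a contradiction. ∎

**Proof of Lemma 5.** Write $\lambda$ for $\lambda_v$, and let $r=10s+1$. Split the count at random into $r$ pairs of independent $\mathrm{Poi}(\lambda/r)$ variables. Apply Lemma 1 with $L=\lceil C'tr/\gamma^3\rceil$, where $C'$ is a large absolute constant. Since $r/L\le\gamma^2\theta/C'$, inequality (4) shows that $\xi\sim\mathsf K_{\lambda/r}$ satisfies
$$
\mathbb E|r\xi-\lambda|\le\gamma(\lambda\vee\theta)/20 .
$$
By Markov's inequality, the event $\{r\xi>(1+\gamma/2)\theta\}$ has probability at most $1/10$ when $\lambda\le\theta$, and at least $4/5$ when $\lambda\ge(1+\gamma)\theta$.

Let $f(\xi_1,\dots,\xi_r)$ indicate that this event holds for a majority of the coordinates. Under $\mathsf K_{\lambda/r}^{\otimes r}$, in either case the majority is wrong with probability at most $e^{-0.18r}\le e^{-s}/2$.

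Define $\hat\phi_{\theta,s}$ as the integral of $f$ against the product of the $r$ signed measures $\hat{\mathsf K}$. By (3), it is bounded by $e^{4Lr}=\exp(O_\gamma(ts^2))$. Its mean differs from $\int f\,d\mathsf K_{\lambda/r}^{\otimes r}\in[0,1]$ by at most $2re^{-L}\le e^{-s}/2$. ∎
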